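# Critical stochastic quantization at weak coupling: the dynamical $\Phi^4_4$ and $\Phi^6_3$ equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dynamical $\Phi^4$ equation in the critical dimension four, with coupling $\hat g/|\log\varepsilon|$ and $\hat g$ small, converges after mass renormalization to a linear stochastic heat equation. The interaction survives as a factor $(1+9\hat g/16\pi^2)^{-1/3}$ in the mass. In dimension three we prove that the critical quintic equation converges to the dynamical $\Phi^4_3$ model whenever the quintic coupling is $o(|\log\varepsilon|^{-2})$. Both results hold on every bounded time interval. The proof controls perturbation theory up to order $|\log\varepsilon|$ without Feynman diagrams.

## 1. Results

Let $d\in\{3,4\}$ and put
$$a=\tfrac{d-2}2,\qquad p=1+\tfrac2a,\qquad D=d+2,\qquad N=\log(1/\varepsilon).$$
The scaling-critical nonlinearity is $u^p$: quintic for $d=3$ and cubic for $d=4$. Let $\xi$ be space-time white noise on $\mathbb R\times\mathbb T^d$. Let $\xi_\varepsilon$ be its spatial convolution with $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$, where $\rho$ is a real even Schwartz function of integral one. All equations start from $u(0)=0$.

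Let $\|f\|_T=\sup\ell^{a+1/20}|\langle f,\varphi^\ell_z\rangle|$. The supremum runs over $\ell\le1$, points $z=(t,x)$ with $t\le T$, and $\varphi$ supported in $[-1,0]\times[-1,1]^d$ with $\|\varphi\|_{C^2}\le1$. Here $\varphi_z^\ell$ is the $L^1$-preserving parabolic rescaling of $\varphi$ at $z$. We say that $u_\varepsilon$ *converges globally* to $u$ if, for every $T$, it exists on $[0,T]$ with probability tending to one and $\|u_\varepsilon-u\|_T\to0$ in probability.

**Theorem A.** *Let $d=4$. There is $c_0>0$ with the following property. If $Ng_\varepsilon\to\hat g\in(-c_0,c_0)$, there are constants $C_\varepsilon$ such that, for every $\mu\in\mathbb R$, the solution of*
$$\partial_tu_\varepsilon=\Delta u_\varepsilon-g_\varepsilon u_\varepsilon^3+(C_\varepsilon-\mu)u_\varepsilon+\xi_\varepsilon$$
*converges globally to the solution of*
$$\partial_tu=\Delta u-\mu\Big(1+\frac{9\hat g}{16\pi^2}\Big)^{-1/3}u+\xi .$$

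**Theorem B.** *Let $d=3$, $\lambda>0$ and $N^2g_\varepsilon\to0$. There are constants $C_\varepsilon,\widetilde C_\varepsilon$ such that the solution of*
$$\partial_tu_\varepsilon=\Delta u_\varepsilon-g_\varepsilon u_\varepsilon^5+\widetilde C_\varepsilon u_\varepsilon^3+C_\varepsilon u_\varepsilon+\xi_\varepsilon$$
*converges globally to the dynamical $\Phi^4_3(\lambda)$ model.*

To specify this model, let $q_t$ be the heat kernel on $\mathbb R^d$ and let $\mathcal C$ be the covariance of the stationary solution of $(\partial_t-\Delta+1)X=\xi_\varepsilon$. Put $C^{(1)}=\mathcal C(0)$ and $C^{(2)}=2\int_{t>0}e^{-t}q_t(x)\mathcal C(t,x)^2\,dt\,dx$. The only result on singular SPDEs that we use is the following.

**Fact** ([H, CC, MW]). For $d=3$ and $\lambda>0$, the solutions of
$$\partial_tu=\Delta u-\lambda u^3+(3\lambda C^{(1)}-9\lambda^2C^{(2)})u+\xi_\varepsilon\tag{1.1}$$
converge in probability in $C([0,T];C^{-1/2-\kappa})$ for all $T,\kappa>0$. The limit is $\Phi^4_3(\lambda)$.

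### Previous results

Hairer–Xu [HX] and Erhard–Xu [EX] treated quintic couplings of size $\varepsilon$. Chen–Kusuoka [CK] reached $\varepsilon^\alpha$ with $\alpha\in(5/6,1)$, locally in time and for well-prepared data. Duch's general theorem [Du] allows, in its own setting, any positive power of $\varepsilon$, locally in time and near equilibrium. These results are subcritical: they expand to a fixed finite order. Theorem B covers every $\alpha>0$, and also logarithmically small couplings, for which no fixed order gains a power of $\varepsilon$.

For critical equations with infinitely many renormalizations, Gabriel–Rosati [GR] proved term-by-term convergence for the linear four-dimensional Anderson model. Deng–Shen [DS] then proved convergence for that model at small weak coupling, and left $\Phi^4_4$ for future work. Theorem A treats this nonlinear problem. To my knowledge it is the first convergence theorem for the $\Phi^4_4$ dynamics in its critical window. Other results on critical equations use an Itô structure [CSZ] or a Gaussian invariant measure [CET, CMT], or concern random initial data [GRZ].

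The static lattice models are understood even at fixed coupling [GK, BBS, ADC, BLS]. The exponent $1/3$ in Theorem A is that of the logarithmic correction to the susceptibility in [BBS]. We do not treat fixed coupling, large $\hat g$, the window $g_\varepsilon\asymp1/N$ in dimension three, or nonzero initial data.

### Method

We use an effective-force recursion in the spirit of Kupiainen [K], with renormalization conditions as in Polchinski [P] and Duch [Du]. As in [DS], we truncate perturbation theory at order comparable to $N$.

The new ingredient is a norm on random power series that measures the term of order $i$ by its moments up to order $Q/2i$. This norm is submultiplicative. Averaging improves it at the central limit rate, and expectations factorize up to $O(1/Q)$. With $Q$ a large multiple of $N$, the marginal terms can therefore be summed over all scales.

We choose, in this order, a large $L$, a small $\delta$ and a large $B$. Constants $C$ depend on none of them. Constants $C_L$ may depend on $L$, and constants $C'$ on all three. None depends on $\varepsilon$, the scale or the order.

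## 2. The recursion

For $z=(t,x)$ put $|z|=\max(|t|^{1/2},|x|_\infty)$. Multi-indices $\alpha$ carry their parabolic degree $|\alpha|$. A box of side $r$ has duration $r^2$. Functions on $\mathbb H=(0,\infty)\times\mathbb R^d$ are extended by zero. A kernel is *causal* if it is supported in $t\ge0$.

Let $G$ be convolution with $q_t(x)1_{t>0}$, let $\xi^+=1_{t>0}\xi_\varepsilon$, and let $\ell_n=L^n\varepsilon$. We only use levels $n$ with $\ell_n\le1/10$. Write $n(\ell)$ for the last level with $\ell_n\le\ell$.

Fix a smooth probability density $\vartheta$ supported in $(1/4,1/2)$. Let $b_n$ be convolution with $\ell_n^{-2}\vartheta(t/\ell_n^2)q_t(x)$, and set
$$K_{j,n}=b_{j+1}\cdots b_n,\quad K_n=K_{0,n},\quad \Gamma_n=(1-b_{n+1}^2)G,\quad\Gamma_{<n}=(1-K_n^2)G,$$
$$Y_n=\Gamma_nK_n\xi^+,\qquad X_n=\Gamma_{<n}\xi^+ .$$
Kernels of the form $f(t)q_t(x)$ compose by convolving the functions $f$. Hence for $j<n$ the kernel $K_{j,n}$ is a probability density supported in $\ell_n^2/4\le t\le\ell_n^2$, and
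$$|\partial^\alpha K_{j,n}(z)|\le C_\alpha\ell_n^{-D-|\alpha|}e^{-|z|/\ell_n}.\tag{2.1}$$
Also $0\le\Gamma_n\le q_t1_{t\le\ell_{n+1}^2}$. The kernel of $\Gamma_{<n}$ is $\chi_n(t)q_t(x)$, where $\chi_n(t)=\mathbb P(\sum_{j=1}^n\ell_j^2S_j>t)$ and the $S_j$ are independent with density $\vartheta*\vartheta$.

Introduce a parameter $\tau$, eventually set to $1$. Let $P$ be an odd polynomial of degree at most $p$ whose coefficients are polynomials in $\tau$ without constant term. The *flow* of $P$ is defined, as a formal series in $\tau$, by $H_0[\phi]=P(\phi)$ and
$$\widetilde H_n[\phi]=H_n\big[\phi+\tau Y_n+\Gamma_n\widetilde H_n[\phi]\big],\qquad H_{n+1}=\mathcal S_n\widetilde H_n,\tag{2.2}$$
where $\mathcal S_nH[\phi]=b_{n+1}H[b_{n+1}\phi]$. The equation at level $n$ is
$$\phi=G(\tau K_n\xi^++H_n[\phi]).\tag{2.3}$$
At level $0$ this is the SPDE.

Suppose that $\phi$ solves (2.3) at level $n+1$, and write $b=b_{n+1}$. Its *lift* is $\psi=b\phi+\tau Y_n+\Gamma_n\widetilde H_n[b\phi]$. Since $b^2G+\Gamma_n=G$, the lift solves (2.3) at level $n$, and $b\psi=\phi$.

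Induction on $n$ gives
$$H_n[\phi]=K_nP(U),\qquad U=K_n\phi+\tau X_n+\Gamma_{<n}P(U).\tag{2.4}$$
The field $X_n$ is stationary for $t>2\ell_n^2$, with covariance
$$\mathcal C_n(t,x)=\int_0^\infty\chi_n(s)\chi_n(s+|t|)\,q^\varepsilon_{2s+|t|}(x)\,ds.\tag{2.5}$$
Here $q^\varepsilon_v$ is the periodization of $q_v*\rho_\varepsilon*\rho_\varepsilon$, and $|q_v^\varepsilon|\le C(1+(v+\varepsilon^2)^{-d/2})$.

We record one Gaussian computation. Let $h(u)=u^3-3\tau^2\sigma^2u$, let $e_n=\mathcal C_n(0)-\sigma^2$, and let $U=x+\tau X_n$ with $x$ constant. In the stationary region, writing $\mathcal C_n=\mathcal C_n(z-z')$, Wick's formula gives
$$\begin{aligned}\mathbb Eh(U)&=x^3+3\tau^2e_nx,\\ \mathbb E\,h'(U(z))U(z')&=3x(x^2+\tau^2e_n)+6\tau^2\mathcal C_nx,\\ \mathbb E\,h'(U(z))h(U(z'))&=3(x^2+\tau^2e_n)(x^3+3\tau^2e_nx+6\tau^2\mathcal C_nx)+18\tau^4\mathcal C_n^2x.\end{aligned}\tag{2.6}$$

## 3. An algebra of random power series

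Fix $Q\ge16$, put $I=\lfloor Q/16\rfloor$, and work modulo $\tau^{I+1}$. A *coefficient* is a series $k=\sum_ik_i\tau^i$ of measurable, complex, spatially periodic random fields on $\mathbb H$. We require that $k_0$ is deterministic and that $k$ is even or odd under $\xi\to-\xi$.

For deterministic $k$ let $\|k\|=\sum_i16^i\sup|k_i|$. For any $k$ with $k_0=0$ and $\nu=1,2,3$, let
$$[k]_\nu=\sum_{i=1}^I16^i\sup_z\ \sup_{2\le s\le2^{-\nu}Q/i}(Q/s)^{\nu/2}\|k_i(z)\|_{L^s}.$$

**Lemma 1.** *If $k_0=k'_0=0$, then*
$$[kk']_1\le[k]_1[k']_1,\quad[kk']_2\le2[k]_1[k']_1,\quad[kk']_3\le3[k]_1[k']_2,\quad\|\mathbb E(kk')\|\le\tfrac2Q[k]_1[k']_1 .$$

*Proof.* For the first bound consider $k_ik'_j$, with $j\le i$ by symmetry. Let $2\le s\le Q/(2(i+j))$. Apply Hölder's inequality with $s_2=Q/(2j)$ and $1/s_1=1/s-1/s_2$. Then $s_1\le\min(2s,Q/(2i))$ and $s_2/Q\le1/2$, which gives the bound. The other three follow from Cauchy–Schwarz. ∎

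Write $k^\circ=k-\mathbb Ek$ and define
$$\|k\|=\|\mathbb Ek\|+C_0\big([k^\circ]_1+1_{k\text{ even}}[k^\circ]_2\big).$$
For a large absolute constant $C_0$, Lemma 1 gives
$$\|kk'\|\le\|k\|\|k'\|,\quad\|\mathbb E(kk')-\mathbb Ek\,\mathbb Ek'\|\le\tfrac2Q\|k\|\|k'\|,\quad\|k_i(z)\|_{L^{Q/2i}}\le16^{-i}\|k\|.\tag{3.1}$$
Lowering $Q$, and truncating accordingly, does not increase $\|k\|$. For odd $k$ it does not increase $Q^{-1/2}\|k\|$.

The proof of the next lemma follows Latała's method [La]. It matters that no moment above $s$ is used.

**Lemma 2.** *Let $Z_1,\dots,Z_M$ be independent and centred, with $\|Z_j\|_{L^v}\le\sigma_v$ for $2\le v\le s$.*

*(a) If $\sigma_v\le\sqrt v$, then $\|\sum Z_j\|_{L^s}\le C\sqrt{Ms}$.*

*(b) If $\sigma_v\le v$ and $s\ge3$, then $\|\sum Z_j\|_{L^s}\le C(\sigma_2\sqrt{Ms}+M^{1/3}s)$.*

*Proof.* We may assume that the variables are real. Taylor's formula to order $\lceil s\rceil-1$, with Hölder remainder, gives
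$$|y+x|^s\le|y|^s+s|y|^{s-2}yx+\sum_{2\le j<s}\binom sj|y|^{s-j}|x|^j+2|x|^s.$$
Add the variables one at a time. The linear term has mean zero, so for every $A>0$,
$$\Big\|\sum Z_j\Big\|_{L^s}\le A(1+\epsilon)^{M/s},\qquad\epsilon=\sum_{2\le j<s}\Big(\frac{es\sigma_j}{jA}\Big)^j+2\Big(\frac{\sigma_s}A\Big)^s.$$
In (a) take $A=4e\sqrt{Ms}$. The $j$th term is at most $4^{-j}(s/(Mj))^{j/2}$. Thus $\epsilon\le s/M$ if $M\ge s$, and $\epsilon\le e^{s/M}$ otherwise. In (b) take $A=4e(\sigma_2\sqrt{Ms}+M^{1/3}s)$, which gives $\epsilon\le s/M$. In all cases $(1+\epsilon)^{M/s}\le2e$. ∎

A coefficient has *range* $r$ if:

- $k(z)$ depends only on the white noise within distance $r$ of $z$;
- for $t>r^2$, it is a fixed function of the noise shifted by $z$.

We write $\bar k$ for the constant value of $\mathbb Ek(z)$ on $t>r^2$.

**Lemma 3.** *Let $k$ be centred and of range $r$. Let $r\le r'\le\ell'\le1/10$ and $\theta=r'/\ell'>0$. Let $|f|\le1$ be deterministic and supported in a box of side $\ell'$, and put $k^f=\ell'^{-D}f*k$.*

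*(a) $\|k^f\|\le C\theta^{D/2}\|k\|$.*

*(b) If $k$ is odd, then $\|k^f\|\le C\theta^{D/2}(Q^{-1}+\theta^{1/2})(\|k\|+[k]_3)$.*

*(c) If $k$ vanishes for $t>r^2$, then $\|k^f\|\le C\theta^{D/2+1}\|k\|$.*

*Proof.* Fix $i$ and $z$. Cut the box into $M\le C\theta^{-D}$ cells of side $r'$. Then $k_i^f(z)=\theta^D\sum Z_j$, where each $Z_j$ obeys the moment bounds of $k_i$. The cells split into a bounded number of classes within which the $Z_j$ are independent.

Lemma 2(a) gives (a); for $[\cdot]_2$ use $v\le\sqrt{vs}$. It also gives (c), because only $C\theta^{2-D}$ cells then contribute.

For (b), normalize the two suprema defining $[\cdot]_1$ and $[\cdot]_3$ at order $i$ to be at most one. Let $3\le s\le Q/2i$. Then $\|Z_j\|_{L^2}\le CQ^{-3/2}$. Moreover $\|Z_j\|_{L^v}\le2v/\sqrt{sQ}$ for $2\le v\le s$: use $[\cdot]_3$ if $v\le s/4$ and $[\cdot]_1$ otherwise. Lemma 2(b) bounds the sum by $C\sqrt{s/Q}\,(M^{1/2}/Q+M^{1/3})$. This suffices since $D/6\ge1/2$. For $s<3$ use the bound at $s=3$. ∎

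## 4. One step of the flow

### Norms and couplings

An *atom* of degree $m\ge0$ and range $r$ is a map
$$\phi\mapsto k(z)\prod_{j=1}^m\phi(z-y_j),\qquad y_j\in[0,\infty)\times\mathbb R^d,\quad|y_j|\le r.$$
Here $k$ has range $r$, and is even for odd $m$ and odd for even $m$. The field $\phi$ on $\mathbb H$ need not be periodic.

A *functional* is an integral of atoms of bounded degree against a deterministic positive measure. Its degree $m$ part at $z$ is given by a random symmetric measure on $\mathbb H^m$. We identify two representations if these measures agree almost surely for each $z$. Fubini's theorem then justifies all substitutions below.

All functionals, though not their individual atoms, are taken to commute with the joint reflection $x\to-x$ of field and noise. We write $H^{(m)}$ and $H^{\ge m}$ for the parts of degree $m$ and of degree at least $m$. "Order" always refers to $\tau$.

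In this section $(Q_n)$ is any nonincreasing sequence with $Q_n\ge16$. At level $n$ we use $Q=Q_n$, the truncation order $I_n=\lfloor Q_n/16\rfloor$, and the field radius
$$R_n=\delta^{-1}Q_n^{1/2}\ell_n^{-a}.$$
The *cost* of an atom is
$$\ell_n^2R_n^{m-1}(1+r/\ell_n)^4\|k\|.$$
Let $\|H\|_n$ be the infimum of the total cost over all representations of $H$. Define $\|H\|_n^-$ in the same way, with an extra factor $2^{-m}$ in the cost. Lowering $Q_n$ increases no cost.

Substituting atoms into an atom produces an atom. Its range is at most the outer range plus the largest inner range. So (3.1) gives
$$\|H^{(m)}[\Psi_1,\dots,\Psi_m]\|_n^-\le\|H^{(m)}\|_n\prod_j\|\ell_n^{-2}\Psi_j\|_n^-,\qquad\|\ell_n^{-2}\mathrm{id}\|_n^-\le\tfrac12.\tag{4.1}$$
In particular, on the ball $\|\ell_n^{-2}\Psi\|_n^-\le3/4$, the map $\Psi\mapsto H\circ\Psi$ is bounded by $\|H\|_n$. Its first two derivatives are bounded there by $C\|H^{\ge1}\|_n$.

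Convolution with a causal kernel $\mathsf K$ has norm at most $\int|\mathsf K|(1+|y|/\ell_n)^4dy$. For $\ell_n^{-2}\Gamma_n$ this is at most $C_L$.

Next suppose that the $L^2$ norm of $\mathsf K$ on $\{|z|\ge v\ell_n\}$ is at most $A(1+v)^{-10}$ for all $v\ge0$. Splitting $\mathsf K$ into dyadic annuli gives
$$\|\tau\,\mathsf K*(1_{t>0}\xi)\|_n\le C\delta\ell_n^{2+a}A.\quad\text{In particular, }\ \|\ell_n^{-2}\tau Y_n\|_n\le C_L\delta.\tag{4.2}$$
Indeed, the $j$th piece is Gaussian of range $2^j\ell_n$, and periodization costs at most $C2^{jd/2}$.

Replacing each $k$ by $\bar k$ gives a deterministic translation-invariant functional $\bar H$. It is the limit of $\mathbb EH$ under translation to $t=+\infty$, so it does not depend on the representation. It acts on fields on all of $\mathbb R^{1+d}$.

For odd $m\le p$ and for $|\alpha|=2$, put
$$E_m[\phi]=K_n(K_n\phi)^m,\qquad E_\alpha[\phi]=K_n^2\partial^\alpha\phi.$$
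The letter $\iota$ denotes either kind of index. The *couplings* of $H$ are defined as follows:

- $c_m(H)$ is the coefficient of $x^m$ in $\bar H[x]$, for constant $x$;
- $c_\alpha(H)=(\bar H^{(1)}-c_1E_1)[z^\alpha/\alpha!](0)$.

The couplings $c_m$ with $m<p$ are *relevant* and are collected in $c^{\rm rel}$. The others are *marginal*. Put $|c_m|_n=\ell_n^2R_n^{m-1}\|c_m\|$ and $|c_\alpha|_n=\|c_\alpha\|$, and sum these norms for collections of couplings. Then $c_\iota(E_{\iota'})=1_{\iota=\iota'}$, and
$$c(\mathcal S_nH)=c(H),\qquad|c(H)|_n\le C\|H\|_n^-,\qquad\Big\|\sum c_\iota E_\iota\Big\|_n\le C|c|_n.\tag{4.3}$$
At level $0$ the last bound requires $c_\alpha=0$. We use it there only for local polynomials $P(\phi)$.

### Scaling

**Lemma 4.** *(a) Let $H$ have degree zero, let $j<n$, and let $\mathsf K$ be causal with $|\mathsf K|\le\ell_n^{-D}e^{-|z|/\ell_n}$. Then $\|\mathsf KH\|_n\le C\|H\|_j$. The bound for an atom gains a factor $Q_j^{-1}+L^{(j-n)/2}$ if $\|k\|$ is replaced by $\|k\|+[k]_3$. It gains a factor $L^{j-n}$ if $k$ vanishes for $t>r^2$.*

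*(b) $\|\mathcal S_nH\|_{n+1}\le C_L\|H\|_n^-$.*

*(c) If $H[0]=0$ and $c(H)=0$, then $\|\mathcal S_nH\|_{n+1}\le CL^{-1/2}\|H\|_n\le\frac14\|H\|_n$.*

*Proof.* Let $\ell<\ell'$ be the two scales and $\Lambda=\ell'/\ell$. We may keep $Q$ fixed and lower it afterwards. The change of scale multiplies $\ell^2R^{m-1}$ by $\Lambda^{D/2-ma}$, and the convolutions cost $C^{m+1}$. For large $L$ this proves (b).

Call an atom *long* if $r>\ell'/3$. Its range weight decreases by a factor $(4/\Lambda)^4$. Its cost is therefore multiplied by at most $C^{m+1}\Lambda^{-1-ma}$, which suffices for every claim.

For a short atom write $k=k^\circ+(\mathbb Ek-\bar k)+\bar k$, and put $b=b_{n+1}$.

*The centred part.* Its image under $\mathcal S_n$ is
$$\int\Big(\int b(v)\prod_jb(y_j'-y_j-v)\,k^\circ(z-v)\,dv\Big)\prod_j\phi(z-y_j')\,dy'.$$
Cut the $v$ integral into boxes of side $\ell'$. For the box centred at $v_0$, let $S=(|v_0|+\sum_j|y_j'-v_0|)/\ell'$. By (2.1) the deterministic factor is at most $C^{m+1}\ell'^{-D(m+1)}e^{-S}$. The resulting atom has range at most $C\ell'(1+S)$.

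Apply Lemma 3(a) with $r'=\max(r,\ell)$, so that $\theta\le(1+r/\ell)/\Lambda$. After integrating in $y'$ and summing over boxes, the cost is multiplied by at most $C^{m+1}\Lambda^{-ma}$. For $m\ge1$ this is at most $CL^{-1/2}$.

For $m=0$ we have $k=k^\circ$, and the same argument with $\mathsf K$ in place of $b$ proves (a). The two improvements follow from Lemma 3(b) and (c), since $D/2+1\le4$.

*The boundary part.* The coefficient $\mathbb Ek-\bar k$ is supported in $t\le r^2\le\ell'^2/9$, where $b\phi=0$. Its image vanishes.

*The mean part.* Here $m$ is odd. If $m\ge p+2$, then $C^{m+1}L^{D/2-ma}\le C/L$.

If $m\le p$, Taylor expand $\prod_j(b\phi)(z-y_j)$ in the $y_j$ to parabolic degree $o=D/2-ma\in\{0,1,2\}$, placing the derivatives on $b$. By (2.1) the remainder gains $C(r/\ell')^{o+1}$, so its cost is multiplied by at most $C/L$.

The Taylor polynomials of all atoms, short and long, integrate to zero. Their terms of even degree vanish because $c(H)=0$, and those of degree one vanish by reflection symmetry. It therefore suffices to bound the Taylor polynomials of long atoms. For these the cost ratio is at most $CL^o(r/\ell')^2(1+r/\ell)^{-4}\le CL^{-2}$. ∎

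Decompose a functional into its degree zero part, its local part $\sum c_\iota E_\iota$, and the rest. Lemma 4 and (4.3) then give
$$\|\mathcal S_nH\|_{n+1}\le C\|H\|_n+CL^2|c^{\rm rel}(H)|_n.\tag{4.4}$$

**Proposition 5.** *Let $H$ vanish at $\tau=0$ and satisfy $\|H\|_n\le4\delta$. Define $\widetilde H$ by (2.2).*

*(a) $\|\widetilde H\|_n^-\le\|H\|_n$ and $\|\widetilde H-H\|_n^-\le C_L\delta\|H^{\ge1}\|_n$.*

*(b) $|c(\widetilde H)-c(H)|_n\le C_L\delta\,(Q_n^{-1}+|c^{\rm rel}(H)|_n)$. Moreover, with $\gamma=\int\Gamma_n$,*
$$c_1(\widetilde H)=\frac{c_1(H)+\mathcal E(H)}{1-\gamma c_1(H)},\qquad\ell_n^2\|\mathcal E(H)\|\le C\delta/Q_n.$$

*(c) For $n'>n$,*
$$\|K_{n,n'}(\widetilde H[0]-H[0])\|_{n'}\le C_L\delta^2\big(Q_n^{-1}+|c_1(H)|_n+L^{(n-n')/2}\big).$$

*(d) If $\|H\|_n,\|H'\|_n\le2\delta$, then*
$$\|\mathcal S_n\widetilde H-\mathcal S_n\widetilde H'\|_{n+1}\le C\|H-H'\|_n+CL^2|c^{\rm rel}(H-H')|_n.$$

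*Proof.* (a) Each Picard iteration in (2.2) fixes one more order. By (4.1) and (4.2), all iterates have norm at most $\|H\|_n$, and the shift $\tau Y_n+\Gamma_n\widetilde H$ has norm at most $C_L\delta\ell_n^2$. Both bounds follow.

Because of the truncation, $H\mapsto\widetilde H$ is a polynomial map. Cauchy's estimates on complex lines therefore apply to it.

(d) By (a) and Cauchy's estimate, $H\mapsto\widetilde H-H$ is $C_L\delta$-Lipschitz on the ball of radius $2\delta$. Combine this with Lemma 4(b) and (4.4).

(b) By (3.1), factorizing the mean of a product of $m+1$ coefficients gives a relative error at most $2m/Q_n$. The factor $m$ is absorbed by $(3/4)^m$. Hence
$$\overline{\widetilde H}=\bar H\circ(\mathrm{id}+\Gamma_n\overline{\widetilde H})$$
up to an error of norm $C\delta/Q_n$. Write $c=c(H)$, $\tilde c=c(\widetilde H)$ and $v=1+\gamma\tilde c_1$. Evaluating on constants gives, up to such errors,
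$$\tilde c_1=c_1v,\qquad\tilde c_3=c_3v^3+\gamma c_1\tilde c_3,\qquad\tilde c_5=c_5v^5+3\gamma c_3\tilde c_3v^2+\gamma c_1\tilde c_5.$$
The last equation is needed only for $d=3$. The first is the asserted formula, and it bounds $\tilde c_1$ in terms of $c_1$. Every correction contains a relevant coupling and at least one further coupling.

The linear part changes by $\bar H^{(1)}\Gamma_n\overline{\widetilde H}{}^{(1)}$. All three kernels have vanishing first spatial moments. So each term in a moment of degree at most two of their convolution contains $c_1$ or $\tilde c_1$. This bounds the change in $c_\alpha$.

(c) We have $\widetilde H[0]-H[0]=H^{\ge1}[\Psi]$, where $\Psi=\tau Y_n+\Gamma_n\widetilde H[0]$ is odd and $\|\ell_n^{-2}\Psi\|_n\le C_L\delta$.

Consider the atoms of $H$ of degree at least two, and the centred parts of its linear atoms. After substitution, Lemma 1 bounds $[\cdot]_3$ of the coefficient by $C$ times the product of the norms of its factors. In the first case, use $[\cdot]_2$ for the product of two factors from $\Psi$ and $[\cdot]_1$ for the odd remainder. In the second, use $[k^\circ]_2$. The first improvement in Lemma 4(a) now applies.

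The second improvement applies to the boundary parts of the linear atoms.

It remains to treat $\bar H^{(1)}\Psi$. This is $c_1\Psi$ plus an integral of terms $\bar k\,(\Psi(\cdot-y)-\Psi)$. Move the difference onto $K_{n,n'}$. If $|y|\le\ell_{n'}$, then (2.1) gains $|y|/\ell_{n'}\le L^{n-n'}r/\ell_n$. Otherwise the range weight gains $CL^{4(n-n')}$. Lemma 4(a) completes the proof. ∎

## 5. The counterterms

From now on, unless stated otherwise,
$$Q_n=B\min(N,\ell_n^{-1/20}).$$
For large $B$,
$$\sum_nQ_n^{-1}\le C/B,\qquad2^{-I_n}\le\ell_n^{10},\qquad Q_n/Q_{n+1}\le L^{1/20}.\tag{5.1}$$

We first define a reference flow $H_n^{\rm ref}$. For $d=4$ it is zero. For $d=3$ it is the flow of
$$P^{\rm ref}(u)=-\tau\lambda(u^3-3\tau^2C^{(1)}u)-9\tau^6\lambda^2C^{(2)}u,$$
which gives (1.1) at $\tau=1$.

**Lemma 6.** *Let $d=3$. There is $\epsilon_0>0$ such that, with $\lambda_n=\epsilon_0\ell_n^{-9/10}$, we have $\|H_n^{\rm ref}\|_n\le\delta|\lambda|/\lambda_n$ for all complex $|\lambda|\le\lambda_n$.*

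*Proof.* Formula (2.5) and its analogue for $\mathcal C$ give
$$|\mathcal C_n|+|\mathcal C|\le C(|t|+\varepsilon^2)^{-1/2},\qquad|\mathcal C_n-\mathcal C|\le C\ell_n^{-1}.$$
With $\sigma^2=C^{(1)}$ it follows that
$$|e_n|\le C\ell_n^{-1},\qquad\int\Gamma_{<n}|\mathcal C_n|\le C\ell_n,\qquad\Big|2\int\Gamma_{<n}\mathcal C_n^2-C^{(2)}\Big|\le C|\log\ell_n|.$$
By (2.4) and (2.6), the coefficient of $\lambda$ in $(c_1,c_3)$ is $(O(\ell_n^{-1}),O(1))$. That of $\lambda^2$ is $(O(|\log\ell_n|),O(\ell_n))$. For $|\lambda|\le\lambda_n$ these terms contribute at most $C'\epsilon_0$ to $|c^{\rm rel}|_n$. This proves the claim at $n=0$.

Assume the claim at level $n$, and let $|\lambda|\le\lambda_{n+1}=L^{-9/10}\lambda_n$. By Cauchy's estimate, the powers $\lambda^j$ with $j\ge3$ contribute at most $CL^{-27/10}\delta$ to $|c^{\rm rel}|_n$. Proposition 5(d) with $H'=0$ gives
$$\|H^{\rm ref}_{n+1}\|_{n+1}\le CL^{-9/10}\delta+CL^{-7/10}\delta+C'\epsilon_0\le\delta$$
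for small $\epsilon_0$. The Schwarz lemma closes the induction. ∎

Given $\lambda$, we can therefore fix $\ell_*\le1/10$, independent of $\varepsilon$, such that for $n\le n_*:=n(\ell_*)$,
$$\|H_n^{\rm ref}\|_n\le\delta,\qquad|c^{\rm rel}(H_n^{\rm ref})|_n\le1/(2Q_n).$$
For $d=4$ take $\ell_*=1/10$.

For $1\le i\le I_0$, let $n_i$ be the last level $n\le n_*$ with $I_n\ge i$. Consider
$$P(u)=-\tau gu^p+\sum_{m<p,\ m\text{ odd}}\ \sum_{i=1}^{I_0}C_{m,i}\tau^iu^m .$$
We impose the renormalization conditions
$$\text{the order }i\text{ parts of }c^{\rm rel}(H_{n_i})\text{ and }c^{\rm rel}(H^{\rm ref}_{n_i})\text{ agree.}\tag{5.2}$$
The order $i$ part of $\widetilde H-H$ involves only lower orders of $H$. So the order $i$ part of $c_m(H_n)$ is $C_{m,i}$ plus terms determined by lower orders. Hence (5.2) determines the $C_{m,i}$ uniquely, as real polynomials in $g$. At $g=0$ it gives the reference flow.

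**Proposition 7.** *There is $c_*>0$ such that, for complex $|g|\le g_{\max}:=c_*N^{-(p-1)/2}$ and all $n\le n_*$,*
$$\|H_n\|_n\le\delta,\qquad|c^{\rm rel}(H_n)|_n\le1/Q_n.$$

*Proof.* Assume both bounds, for all $n$, for the parts of order less than $i$. Proposition 5 then controls $\widetilde H_n-H_n$ through order $i$. In the rest of the proof, everything is truncated at order $i$. Write
$$H_n=H_n[0]+\sum c_\iota(H_n)E_\iota+Z_n.$$
By Proposition 5(b), $|c(H_{j+1})-c(H_j)|_j\le C_L\delta/Q_j$.

For the relevant couplings, sum each order backwards from the level at which (5.2) is imposed. The reference flow satisfies the same increment bound. By (5.1),
$$|c^{\rm rel}(H_n-H^{\rm ref}_n)|_n\le\sum_{j\ge n}L^{-\frac{19}{20}(j-n)}\frac{C_L\delta}{Q_j}\le\frac{C_L\delta}{Q_n}\le\frac1{2Q_n}.$$

For the marginal couplings, sum forwards. Their norms do not increase with the level, so they are bounded by
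$$16c_*(B/\delta^2)^{(p-1)/2}+C_L\delta/B.$$

Next, $H_n[0]=\sum_{j<n}K_{j,n}(\widetilde H_j[0]-H_j[0])$. Proposition 5(c) and (5.1) bound this by $C_L\delta^2$.

Finally $Z_0=0$, and Lemma 4 gives $\|Z_{n+1}\|_{n+1}\le\frac14\|Z_n\|_n+C_L\delta^2$.

Adding the four bounds gives $\|H_n\|_n\le C_L\delta^2+C_L/B+C'c_*$. This is at most $\delta$ if $\delta$, $B$ and $c_*$ are chosen in that order. ∎

**Lemma 8.** *Let $d=4$ and let $P,H_n$ be as in Proposition 7. Let $\kappa(\tau)$ be a polynomial without constant term, with $\|\kappa\|\le A$. Let $H_n+M_n$ be the flow of $P(u)+\kappa u$. Then $\|M_n\|_n\le CA\ell_n^2\le\delta$ whenever $\ell_n$ is below a threshold depending on $A$ but not on $\varepsilon$.*

*Proof.* Put $x_0=A\varepsilon^2$ and $x_{n+1}=L^2x_n(1+C_L(Q_n^{-1}+x_n))$. By (5.1), $x_n\le2A\ell_n^2$ below such a threshold. We show by induction that $|c_1(M_n)|_n\le x_n$ and $\|M_n\|_n\le C_1x_n$.

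The first bound propagates by the formula in Proposition 5(b), since $\ell_n^2\mathcal E$ is $C/Q_n$-Lipschitz by Cauchy's estimate. For the second, Proposition 5(d) gives $\|M_{n+1}\|_{n+1}\le(CC_1+CL^2)x_n$. This is at most $C_1x_{n+1}$ if $C_1=2C$ and $L$ is large. ∎

## 6. From truncated series to solutions

**Proposition 9.** *Let $P,P'$ be real polynomials as in Section 2, depending on $\varepsilon$ and of order at most $I_0$. Let $u_\varepsilon,u'_\varepsilon$ solve the corresponding SPDEs at $\tau=1$. Assume that for some fixed $\ell^\circ>0$:*

1. *$\|H_n\|_n,\|H_n'\|_n\le2\delta$ for $n\le n(\ell^\circ)$;*
2. *$\|H_{n(\ell)}-H'_{n(\ell)}\|_{n(\ell)}\to0$ for each fixed $\ell\le\ell^\circ$;*
3. *$u'_\varepsilon$ converges in probability in $C([0,T];C^{-a-1/80})$ for every $T$.*

*Then $u_\varepsilon$ converges globally to the same limit.*

*Proof.* Fix $T\ge1$ and $\ell\le\ell^\circ$. Let $\mathcal X=C([0,T]\times\mathbb T^d;\mathbb C)$. For a map $H$ defined on a ball of $\mathcal X$, put
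$$\langle H\rangle_n=\ell_n^2R_n^{-1}\sup_{\|\phi\|_\infty<R_n}\|H[\phi]\|_\infty.$$
Note that $4\le R_n/R_{n+1}\le L^2$.

**Step 1: pathwise bounds on the series.** Let $J$ be a functional at level $n$, let $1\le i\le I_n$, and put $s=Q_n/2i$. On the ball of radius $R_n/2$, the order $i$ part $J_i[\phi](z)$ is bounded by $F(z)=\int|k_i(z)|(R_n/2)^m$, the integral being over the atoms. The last bound in (3.1) controls $\|F(z)\|_{L^s}$. Jensen's inequality gives
$$\sup(b_{n+1}F)^s\le C\ell_n^{-D}\int_{[0,T]\times\mathbb T^d}F^s.$$
Therefore
$$\big\|\langle(\mathcal S_nJ)_i\rangle_{n+1}\big\|_{L^s}\le L^4\,16^{-i}(CT\ell_n^{-D})^{1/s}\|J\|_n^-.\tag{6.1}$$
Take $J=\widetilde H_n$. By Markov's inequality,
$$\langle H_{n+1,i}\rangle_{n+1}\le2L^4\delta\,8^{-i}\tag{6.2}$$
outside an event of probability $CT\ell_n^{-D}2^{-Q_n/2}$.

On a box of side $\ell_n$, rescaled to unit size, the Gaussian field $\ell_n^aY_n$ has variance and $L^2$ Hölder modulus bounded by $C_L$. The Gaussian supremum bound gives $\|Y_n\|_\infty\le R_n/32$ outside an event of probability $C_LT\ell_n^{-D}e^{-Q_n}$.

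Let $\Omega_\ell$ be the event that these bounds hold for both flows, all $n<n(\ell)$ and all $i\le I_{n+1}$. By (5.1), $\mathbb P(\Omega_\ell^c)\le C'T\ell$. We work on $\Omega_\ell$.

**Step 2: the exact flow.** Put $\varrho_0=4$ and $\varrho_{n+1}=\varrho_n(4L^4)^{-1/I_{n+1}}$. By (5.1), $\varrho_n\ge2$.

We claim that (2.2) has an exact solution $\widehat H_n$ for $n\le n(\ell)$ with the following properties. It is causal, it is holomorphic for $|\tau|<\varrho_n$ and $\|\phi\|_\infty<R_n$, and it satisfies $\langle\widehat H_n\rangle_n\le\sqrt\delta$. This holds for $\widehat H_0=P$.

Assume it at level $n$, and let $\|\phi\|_\infty<R_{n+1}$. The map
$$\psi\mapsto b_{n+1}\phi+\tau Y_n+\Gamma_n\widehat H_n[\psi]$$
preserves the closed ball of radius $R_n/2$. By Cauchy's estimate, its Lipschitz constant there is at most $CL^2\sqrt\delta\le1/2$. Its fixed point defines $\widehat H_{n+1}[\phi]=b_{n+1}\widehat H_n[\psi]$. For $|\tau|<\varrho_n$,
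$$\langle\widehat H_{n+1}\rangle_{n+1}\le L^4\sqrt\delta,\qquad\langle\widehat H_{n+1}-\widehat H'_{n+1}\rangle_{n+1}\le2L^4\langle\widehat H_n-\widehat H_n'\rangle_n.\tag{6.3}$$

The Taylor polynomial of $\widehat H_{n+1}$ of order $I_{n+1}$ is $H_{n+1}$. By (6.2) it is bounded by $2L^4\delta\le\sqrt\delta/2$ for $|\tau|\le4$. The Taylor remainder is thus at most $2L^4\sqrt\delta$ for $|\tau|<\varrho_n$. By the Schwarz lemma it is at most $\sqrt\delta/2$ for $|\tau|<\varrho_{n+1}$. This proves the claim.

The Schwarz lemma also gives $\langle\widehat H_n-H_n\rangle_n\le2^{-I_n}\le\ell_n^{10}$ at $\tau=1$. From now on $\tau=1$.

**Step 3: comparison of the exact flows.** Let $n=n(\ell)$ and $j=n(\ell')$, with $\ell'<\ell$ fixed. Apply (6.1) to $J=\widetilde H_{j-1}-\widetilde H'_{j-1}$. Assumption 2 and the boundedness of $I_j$ give $\langle H_j-H_j'\rangle_j\to0$ in probability. By (6.3),
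$$\langle\widehat H_n-\widehat H_n'\rangle_n\le\ell_j^{-5}\big(\langle H_j-H_j'\rangle_j+2\ell_j^{10}\big).$$
Letting $\varepsilon\to0$ and then $\ell'\to0$ shows that the left side tends to zero in probability on $\Omega_\ell$.

**Step 4: the solutions.** Let $\pi$ be pointwise truncation of real functions to $[-R_n/2,R_n/2]$. The map $\widehat H_n\circ\pi$ is causal and Lipschitz with constant $C\ell_n^{-2}$. Hence
$$\phi=G(K_n\xi^++\widehat H_n[\pi\phi])$$
has a unique solution on $[0,T]$. Define $\phi'$ in the same way. Gronwall's lemma and Step 3 give $\|\phi-\phi'\|_\infty\to0$ in probability on $\Omega_\ell$.

For small $\varepsilon$ we have $R_n\ge\ell_n^{-a-1/40}$. By assumption 3, the event $\|K_nu'_\varepsilon\|_\infty\le R_n/4$ has probability tending to one as $\varepsilon\to0$ and then $\ell\to0$. Restrict also to this event.

Until $|\phi'|$ first reaches $R_n/2$, it solves (2.3). Repeated lifting then produces a solution of the primed SPDE, which equals $u_\varepsilon'$ by classical uniqueness. Thus $\phi'=K_nu'_\varepsilon$ up to that time, so the threshold is never reached.

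The same holds for $\phi$ once $\|\phi-\phi'\|_\infty<R_n/4$. Its lift is then $u_\varepsilon$, which therefore exists on $[0,T]$. The intermediate lifts give $\|K_ju_\varepsilon\|_\infty,\|K_ju'_\varepsilon\|_\infty\le R_j$ for all $j\le n$.

Finally,
$$u_\varepsilon-u'_\varepsilon=\phi-\phi'+\sum_{j<n}(1-b_{j+1})K_j(u_\varepsilon-u_\varepsilon').$$
Against a test function of scale $r$, the operator $1-b_{j+1}$ gains $C\min(1,\ell_{j+1}^2/r^2)$. So the $j$th summand has $\|\cdot\|_T$ norm at most $C'\ell_j^{1/40}$, and the sum is at most $C'\ell^{1/40}$. Let $\varepsilon\to0$ and then $\ell\to0$. ∎

**Proof of Theorem B.** Take $P$ from (5.2) with $g=g_\varepsilon$, and take $P'=P^{\rm ref}$. The counterterms are the lower-degree coefficients of $P$ at $\tau=1$. The flow is polynomial in $g$ and equals $H^{\rm ref}$ at $g=0$. Proposition 7 and the Schwarz lemma give
$$\sup_{n\le n_*}\|H_n-H_n^{\rm ref}\|_n\le2\delta|g_\varepsilon|/g_{\max}\to0.$$
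Proposition 9 and the Fact complete the proof. ∎

## 7. The limit in dimension four

Let $d=4$ and $Ng_\varepsilon\to\hat g$ with $|\hat g|<c_*$. Let $P$ and $H_n$ be given by (5.2). To verify assumption 2 of Proposition 9, we only need finitely many orders.

We therefore fix an arbitrary $Q\ge16$ and use the norms with this constant $Q$ at every level. The symbol $Q_n$ keeps its meaning from Section 5. Constants in $\lesssim$ and $O(\cdot)$ may depend on $Q,\mu,L,\delta,B$. For the orders $i\le I$ that now occur, $\ell_{n_i}\gtrsim1$. We omit the level from norms when it is clear.

### The linearized flow

Put $\psi=\phi+\tau Y_n$ and $\mathcal T_nH=\mathcal S_n(H[\psi])$. Let $\mathcal T_{j,n}=\mathcal T_{n-1}\cdots\mathcal T_j$. By (4.1) and (4.2),
$$\|\mathcal T_nH-\mathcal S_nH\|\le C_L\delta\|H^{\ge1}\|.\tag{7.1}$$
In the definition of $h$ take $\sigma^2=\mathcal C_{n_*}(0)$, so that $|e_n|\le C\ell_n^{-2}$. With $U_n=K_n\phi+\tau X_n$, define
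$$W_\iota=K_nF_\iota(U_n),\qquad F_1(u)=u,\quad F_\alpha(u)=\partial^\alpha u,\quad F_3=h.$$
The map $\mathcal T_n$ sends $W_\iota$ at level $n$ exactly to $W_\iota$ at level $n+1$. Also $\bar W_1=E_1$, $\bar W_\alpha=E_\alpha$ and $\bar W_3=E_3+3\tau^2e_nE_1$. So every functional at a level $n\ge1$ has a unique decomposition
$$H=\sum w_\iota W_\iota+Z,\qquad c(Z)=0.$$
Here $w_3=c_3$, $w_\alpha=c_\alpha$ and $w_1=c_1-3\tau^2e_nc_3$. At level $0$, the polynomial $P$ is a combination of $W_1$ and $W_3$.

**Lemma 10.** *$\|W_1\|\le C\ell_n^2$, $\|W_\alpha\|\le C$ for $n\ge1$, $\|W_3^{\ge1}\|\le CQ/\delta^2$, and $\|W_3[0]\|\lesssim\sqrt N$.*

*Proof.* The first two bounds follow from (4.2) and (4.3).

For the third, $V_n=W_3^{\ge1}-\bar W_3$ has no couplings, and $V_0=0$. Lemma 4(c) and (7.1) give $\|V_{n+1}\|\le\frac12\|V_n\|+C_L\delta\|\bar W_3\|$. Moreover $\|\bar W_3\|\le C\ell_n^2R_n^2=CQ/\delta^2$.

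For the fourth, write $h(\tau X_n)=\tau^3({:}X_n^3{:}+3v(t)X_n)$. The Wick power is taken with respect to the actual variance. Then $|v(t)|\lesssim\ell_n^{-2}+t^{-1}$, and $v$ is constant for $t>2\ell_n^2$.

Split the kernel of $X_n$ into the ball $|x|\le\ell_n$ and dyadic annuli. This gives $X_n=\sum_{j\ge0}X^j$, where $X^j$ has range $C2^j\ell_n$. Within a box of side $\ell_n$, the rapid decay of $q_t*\rho_\varepsilon$ gives two bounds:

- the covariance of $X^j$ is $\lesssim2^{-100j}(|z-z'|+\varepsilon)^{-2}$;
- a spatial average of $X^j(t)$ with bounded weight has variance $\lesssim2^{-100j}\ell_n^{-4}\min(t,\ell_n^2)$.

Since $\int_{|z|\le\ell_n}(|z|+\varepsilon)^{-6}dz\lesssim N$, a weighted box average of ${:}X^{j_1}X^{j_2}X^{j_3}{:}$ has $L^2$ norm $\lesssim2^{-50(j_1+j_2+j_3)}\sqrt N\ell_n^{-3}$. That of $vX^j$ has $L^2$ norm $\lesssim2^{-50j}\ell_n^{-3}$.

Gaussian hypercontractivity extends these bounds to all $s\le Q$. Sum over the indices and over boxes, using (2.1). ∎

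**Lemma 11.** *Let $J$ be a functional at level $j\ge1$. Write $\mathcal T_{j,n}J=\sum w_{\iota,n}W_\iota+Z_n$ with $c(Z_n)=0$. Then*
$$|w_n|_j+2^{n-j}\big(\|Z_n^{\ge1}\|+|w_{n+1}-w_n|_n\big)\lesssim\|J^{\ge1}\|,$$
$$\|w_{3,n}\|+2^{n-j}\|Z_n^{\ge3}\|\lesssim\|J^{\ge3}\|,\qquad\|Z_n\|\lesssim\|J\|+\sqrt N\|J^{\ge3}\|.$$

*Proof.* We have $c(\mathcal S_nZ_n)=0$. So (7.1) gives $|w_{n+1}-w_n|_{n+1}\le C_L\delta\|Z_n^{\ge1}\|$. Lemmas 4(c) and 10 then give $\|Z_{n+1}^{\ge1}\|\le\frac12\|Z_n^{\ge1}\|$. This proves the first estimate.

The map $\mathcal T_n$ does not raise degrees. The part of $J$ of degree at most two therefore contributes neither to $w_3$ nor to $Z^{\ge3}$. The second estimate follows by linearity.

Finally,
$$Z_n[0]=K_{j,n}Z_j[0]+\sum_{j\le i<n}K_{i+1,n}\big(Z_{i+1}[0]-b_{i+1}Z_i[0]\big).$$
By the preceding bounds and Lemma 10, the term in brackets has norm $\lesssim2^{j-i}(\|J\|+\sqrt N\|J^{\ge3}\|)$. The same bound without $2^{j-i}$ holds for $Z_j[0]$. Apply Lemma 4(a). ∎

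Define $\mathcal B_n(H,H')=\mathcal S_n\big(\mathrm dH[\psi]\,\Gamma_nH'[\psi]\big)$, where $\mathrm d$ is the derivative in the field. Put $\Gamma^{(j)}=\Gamma_{<j+1}-\Gamma_{<j}$. Directly from the definitions,
$$\mathcal T_{j+1,n}\mathcal B_j(W_\iota,W_{\iota'})=K_n\big(\mathrm dF_\iota(U_n)\,\Gamma^{(j)}F_{\iota'}(U_n)\big).\tag{7.2}$$
If either index is an $\alpha$, then $c_1$ and $c_3$ of (7.2) vanish in the cases used below, because a derivative falls on a constant. The other cases are computed by (2.6).

The only integral that is not summable over scales is
$$\omega_{j,n}:=\int\Gamma^{(j)}\mathcal C_n=\frac{\log L}{32\pi^2}+O(L^{-j}+L^{j-n}).\tag{7.3}$$
To prove (7.3), note that $q^\varepsilon_v(0)=(4\pi v)^{-2}+O(1+\varepsilon^2v^{-3})$. So (2.5) gives
$$\int q_t(x)\mathcal C_n(t,x)\,dx=\frac1{64\pi^2t}+O(\varepsilon^2t^{-2}+\ell_n^{-2}).$$
For $j\ge1$, the function $\chi_{j+1}-\chi_j$ is supported in $[\ell_j^2/2,2\ell_{j+1}^2]$. With $T_j=\sum_{i=1}^j\ell_i^2S_i$,
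$$\int(\chi_{j+1}-\chi_j)\frac{dt}t=\mathbb E\log T_{j+1}-\mathbb E\log T_j=2\log L+O(L^{-2j}).$$
For $j=0$ we simply have $\omega_{0,n}=O(1)$.

### The running coupling

Write $H_n=\sum w_{\iota,n}W_\iota+Z_n$ with $c(Z_n)=0$. Put $\beta=9/(16\pi^2)$ and $s_n=n\log L/N$.

**Lemma 12.** *Uniformly in $n\le n_*$,*
$$\begin{gathered}\|w_3\|+\|w_\alpha\|\lesssim N^{-1},\qquad\|w_1\|\lesssim N^{-1}+\ell_n^{-2}N^{-3/2},\\ \|H_n\|\lesssim N^{-1/2},\qquad\|Z_n^{\ge1}\|\lesssim N^{-3/2},\qquad\|Z_n^{\ge3}\|\lesssim N^{-2}.\end{gathered}\tag{7.4}$$
*Moreover $Nw_{3,n}=-\tau\hat g\,(1+\beta\tau^3\hat gs_n)^{-1}+o(1)$.*

*Proof.* Let
$$\mathcal N_n=H_{n+1}-\mathcal T_nH_n=\mathcal S_n\big(H_n[\psi+\Gamma_n\widetilde H_n]-H_n[\psi]\big).$$
Then
$$H_n=-\tau g_\varepsilon W_3+w_{1,0}W_1+\sum_{j<n}\mathcal T_{j+1,n}\mathcal N_j.\tag{7.5}$$

Assume (7.4) for orders less than $i$. These orders determine $\mathcal N_n$ through order $i$. For them we have $H_n^{\ge1}=O(N^{-1})$, and
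$$\widetilde H_n[0]=O(N^{-1/2}),\qquad\widetilde H_n^{\ge1}=\sum w_\iota(W_\iota[\psi])^{\ge1}+O(N^{-3/2}).$$
Expanding with (4.1) gives, through order $i$, the bound $\mathcal N_n=O(N^{-3/2})$ and
$$\mathcal N_n^{\ge1}=w_3\,\mathcal S_n\big(\mathrm dW_3[\psi]\,\Gamma_n\widetilde H_n[0]\big)^{\ge1}+O(N^{-2}),\tag{7.6}$$
$$\mathcal N_n^{\ge3}=\sum_{\iota,\iota'}w_\iota w_{\iota'}\mathcal B_n(W_\iota,W_{\iota'})^{\ge3}+O(N^{-5/2}).\tag{7.7}$$
For (7.7), note that inserting only copies of $\widetilde H_n[0]$ into a term of degree at most three leaves degree at most two. Every other omitted term has size $N^{-1}N^{-3/2}$, $N^{-2}N^{-1/2}$, or smaller.

Insert these bounds in (7.5) and use Lemmas 10 and 11. There are $O(N)$ summands. This gives the bounds on $w_3$, $Z^{\ge1}$ and $Z^{\ge3}$, and also $\|Z_n\|\lesssim N^{-1/2}$.

Lemma 11 further gives $\|w_{1,n+1}-w_{1,n}\|\lesssim\ell_n^{-2}N^{-3/2}$. By (5.2), the order $i$ part of $w_1$ is $O(N^{-1})$ at level $n_i$. Summing from that level gives the bound on $w_1$.

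Now consider the main term of (7.6) at level $j$. Up to degree zero, its image under $\mathcal T_{j+1,n}$ is $K_n(h'(U_n)\zeta)$, with $\zeta$ independent of $\phi$. The mean of its linear part is a multiple of $E_1$, so it contributes nothing to $w_\alpha$. Hence $w_\alpha=O(N\cdot N^{-2})$.

The bound on $H_n$ now follows from Lemma 10. This closes the induction and proves (7.4).

To compute $w_3$, use (7.2), (7.5) and (7.7). Terms with an index $\alpha$ contribute zero. Terms with an index $1$ contribute in total $O(N^{-1}\sum_j\ell_j^2\|w_{1,j}\|)=O(N^{-3/2})$. By (2.6), the pair $(3,3)$ contributes $w_{3,j}^2(18\tau^2\omega_{j,n}+O(\ell_j^2/\ell_n^2))$. With (7.3),
$$Nw_{3,n}=-\tau Ng_\varepsilon+\beta\tau^2\frac{\log L}N\sum_{j<n}(Nw_{3,j})^2+O(N^{-1/2}).$$
This system is triangular in the order. Order by order, its Riemann sums converge uniformly to the solution of $y'=\beta\tau^2y^2$ with $y(0)=-\tau\hat g$. ∎

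### The running mass

Let $H_n+M_n$ be the flow of $P(u)-\tau\mu u$. Write $M_n=\kappa_nW_1+M_n'$ with $\kappa_n=c_1(M_n)$. We consider levels with $\ell_n$ below a fixed threshold, small enough that $Q_n\ge Q$ and Lemma 8 applies. Then $\|M_n\|\lesssim\ell_n^2$ and $\|\kappa_n\|\lesssim1$.

**Lemma 13.** *At these levels, $\|M_n'\|\lesssim\ell_n^2N^{-1/2}+\ell_n^4$ and*
$$\kappa_n=-\tau\mu(1+\beta\tau^3\hat gs_n)^{-1/3}+o(1)+O(\ell_n^2).$$

*Proof.* Let $\mathcal N_n'=M_{n+1}-\mathcal T_nM_n$. The nonlinear part of the step vanishes to second order at $H=0$. Hence
$$\|\mathcal N_n'\|\lesssim\|M_n\|(\|H_n\|+\|M_n\|)\lesssim\ell_n^2N^{-1/2}+\ell_n^4.$$
Since $c^{\rm rel}(M_n')=0$, (4.4) and (7.1) give
$$\|M_{n+1}'\|\le C\|M_n'\|+C\|\mathcal N_n'\|.\tag{7.8}$$
The same inequality holds for the parts of degree at least one. As $M_0'=0$ and $C\le L$, the first claim follows.

For the second, let $\widetilde M=\widetilde{(H_n+M_n)}-\widetilde H_n$ and $\psi'=\psi+\Gamma_n(\widetilde H_n+\widetilde M)$. Then $\widetilde M=\kappa_nW_1[\psi]+O(\ell_n^2N^{-1/2}+\ell_n^4)$, and
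$$\mathcal N_n'=\mathcal S_n\big(M_n[\psi']-M_n[\psi]+H_n[\psi']-H_n[\psi+\Gamma_n\widetilde H_n]\big).$$
Using (7.4), we obtain
$$\begin{aligned}(\mathcal N_n')^{\ge1}={}&\kappa_n\sum_\iota w_\iota\big(\mathcal B_n(W_\iota,W_1)+\mathcal B_n(W_1,W_\iota)\big)^{\ge1}\\&+O\big(\ell_n^2N^{-3/2}+\ell_n^4+N^{-1/2}\|(M_n')^{\ge1}\|\big).\end{aligned}$$
By the first claim, the right side is $O(\ell_n^2/N+\ell_n^4)$. By (7.8), so is $(M_n')^{\ge1}$. The error term is therefore $O(\ell_n^2N^{-3/2}+\ell_n^4)$.

Now $\kappa_n=-\tau\mu+\sum_{j<n}c_1(\mathcal T_{j+1,n}\mathcal N_j')$. Lemma 11 gives $\|c_1(\mathcal T_{j,n}J)\|\lesssim\ell_j^{-2}\|J^{\ge1}\|$. So the error terms contribute $O(N^{-1/2}+\ell_n^2)$ in total.

In the main terms use (7.2). The indices $\iota=\alpha$ contribute zero, and $\iota=1$ contributes $O(N^{-1/2})$ in total. By (2.6), $\iota=3$ contributes $\kappa_jw_{3,j}(6\tau^2\omega_{j,n}+O(\ell_j^2/\ell_n^2))$. Thus
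$$\kappa_n=-\tau\mu+\frac\beta3\tau^2\frac{\log L}N\sum_{j<n}(Nw_{3,j})\kappa_j+O(N^{-1/2}+\ell_n^2).$$
Lemma 12 and induction on the order give the stated limit. It is the solution of $\kappa'=\frac\beta3\tau^2y\kappa$ with $\kappa(0)=-\tau\mu$. ∎

**Proof of Theorem A.** Choose $c_0\le c_*$ with $16^3\beta c_0\le1/2$. Let $C_\varepsilon$ be the linear coefficient of $P$ at $\tau=1$. It does not depend on $\mu$.

Let $\kappa^*$ be the series $-\tau\mu(1+\beta\tau^3\hat g)^{-1/3}$, truncated at order $I_0$. Then $\|\kappa^*\|\le32|\mu|$ and $\kappa^*(1)\to-\mu(1+\beta\hat g)^{-1/3}$. We apply Proposition 9 to the polynomials $P(u)-\tau\mu u$ and $P'(u)=\kappa^*u$.

Assumption 1 follows from Proposition 7 and Lemma 8, the latter being used with $g=0$ for $P'$. Assumption 3 is the standard convergence of the mollified linear stochastic heat equation.

For assumption 2, fix $\ell$ and take $Q=B\ell^{-1/20}L^{1/20}$, so that $Q\ge Q_{n(\ell)}$. By (2.4),
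$$H_n'=\kappa^*(1-\kappa^*\Gamma_{<n})^{-1}W_1=\kappa^*W_1+O(\ell_n^4).$$
Let $j=n(\ell')$ with $\ell'<\ell$ small and fixed. Then $s_j\to1$, so Lemmas 12 and 13 give
$$\limsup_{\varepsilon\to0}\|H_j+M_j-H_j'\|\lesssim\ell'^4.$$
Apply Proposition 5(d), with the nonincreasing sequence $\min(Q_n,Q)$, from level $j$ to level $n(\ell)$. Each step multiplies the difference by at most $CL^2\le L^3$. The upper limit of the difference at level $n(\ell)$ is therefore $O(\ell')$. Since $\ell'$ is arbitrary, it is zero. Proposition 9 completes the proof. ∎
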